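# The square-root law for the magnetization of the three-dimensional XY model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the nearest-neighbor XY model on $\mathbb Z^3$ in its ordered phase, under a vanishing external field $h$. Spin-wave theory predicts that the magnetization exceeds its spontaneous value by a multiple of $\sqrt h$, so that the longitudinal susceptibility diverges like $h^{-1/2}$. We prove both laws, with the predicted constants, at Lebesgue-almost every temperature in the ordered phase. No low-temperature assumption is made. We also show that the longitudinal fluctuations converge to a double Wiener–Itô integral. The main technical step replaces the longitudinal spin by a quadratic form in the transverse spins. It rests on a Cauchy–Schwarz inequality for two replicas of the model, applied at every dyadic scale.

## 1 Introduction

This paper determines how the ordered XY ferromagnet responds to a weak magnetic field. The model assigns an angle $\theta_x$ to each site of the torus $(\mathbb Z/L\mathbb Z)^3$, $L$ even, with joint density proportional to
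$$
\exp\Big(\beta\sum_{x\sim y}\cos(\theta_x-\theta_y)+h\sum_x\cos\theta_x\Big),\qquad \beta,h>0. \tag{1.1}
$$
Write $\langle\cdot\rangle$ for expectation in the limit $L\to\infty$, and set $c_x=\cos\theta_x$ and $s_x=\sin\theta_x$. The magnetization, the longitudinal susceptibility and the spontaneous magnetization are
$$
M(h)=\langle c_0\rangle,\qquad \chi(h)=M'(h),\qquad m=\lim_{h\downarrow0}M(h).
$$
The ordered phase is the set of $\beta$ with $m>0$. It contains all large $\beta$ by Fröhlich, Simon and Spencer (1976).

The transverse response is fixed by rotation symmetry: $\sum_x\langle s_0s_x\rangle=M/h$. The longitudinal response is subtler. If the coarse-grained spin has a nearly constant length, its longitudinal component is a quadratic function of the transverse one. If the transverse spins are moreover nearly Gaussian, with zero-field covariance $\kappa/(4\pi|x|)$, one is led to
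$$
M(h)-m\sim\frac1{8\pi}\Big(\frac\kappa m\Big)^{3/2}\sqrt h,\qquad h\downarrow0. \tag{1.2}
$$
This is known as the Goldstone singularity. The square root goes back to Holstein and Primakoff (1940). For classical spins, see Patashinskii and Pokrovskii (1973), Fisher, Barber and Jasnow (1973) and Hasenfratz and Leutwyler (1990). Numerical evidence is given by Engels et al. (2000).

Lebowitz and Penrose (1975) proved a lower bound of order $h^{-1/2}$ for $\chi$; see also the correlation inequality of Dunlop and Newman (1975). The general upper bound is $\chi\le M/h$. To our knowledge, no upper bound of the predicted order has been published for (1.1) at any temperature in the ordered phase.

More is known about two-point functions. Bricmont et al. (1981) obtained the order of the zero-field transverse correlation at low temperature. Its exact low-temperature asymptotics were found by Balaban and O'Carroll (1999) for $N$-vector models, and by Dario and Wu (2020) for the Villain model. Qiu (2026) proved rotation invariance of subsequential limits of the full two-point function at every temperature. For $h>0$, Fröhlich and Rodriguez (2012, 2017) proved analyticity and exponential clustering. These results do not determine the singularity of $M$.

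We prove (1.2), and its differentiated form, for almost every $\beta$ in the ordered phase. The null set enters only once, when monotonicity in $\beta$ is used to bound certain $\beta$-derivatives. The main difficulty is to turn these bounds, which concern the nearest-neighbor energy, into a bound on the length of a large block spin. This is done in Lemmas 5.3 and 5.4. The Lee–Yang theorem then supplies the Gaussian approximation. The resulting picture parallels the non-central limit theorems of Taqqu (1975) and Dobrushin and Major (1979), although here no Gaussian field is given in advance.

Section 2 collects notation and classical facts, and Section 3 states the results. Section 4 develops the two-replica inequalities. The theorems are proved in Section 5, and Section 6 lists open questions. Appendix A contains the proofs of three technical lemmas.

## 2 Preliminaries

### 2.1 Notation and terminology

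Joint cumulants are written $\langle A_1;\dots;A_n\rangle$, and $\tau_z$ is translation by $z$. We set
$$
G(x)=\langle s_0s_x\rangle,\qquad H(x)=\langle c_0;c_x\rangle,\qquad \Gamma(x)=\langle c_0c_x\rangle=M^2+H(x),
$$
adding a subscript $h$ when needed. Let $\hat G(p)=\sum_xG(x)e^{ip\cdot x}$ and $\omega(p)=2\sum_{i=1}^3(1-\cos p_i)$. Integrals over $[-\pi,\pi]^3$ use normalized Lebesgue measure.

For a finitely supported integer vector $a=(a_x)$, put $F_a=\cos(\sum_xa_x\theta_x)$. The unit vector at $x$ is $\mathbf 1_x$. A *linear form* is a finite sum $\Lambda=\sum_x(f_xc_x+g_xs_x)$ with complex coefficients, and $|\Lambda|_\infty=\max_x(|f_x|+|g_x|)$.

Let $B_r=\{0,\dots,r-1\}^3$. We write $\bar c_r,\bar s_r$ for the averages of $c_x,s_x$ over $B_r$, and $\mathbb A_r$ for the average over $(w,w')\in B_r^2$. Inside such an average, $G$, $H$ and $\Gamma$ are evaluated at $w-w'$. Define
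$$
P_r=\bar s_r^2,\qquad Q_r=\bar c_r^2+\bar s_r^2=\mathbb A_r\cos(\theta_w-\theta_{w'}),\qquad Z_r=(\bar c_r-M)^2.
$$
These satisfy
$$
2M\bar c_r+P_r=Q_r-Z_r+M^2. \tag{2.1}
$$

Constants in $\lesssim$ and $O(\cdot)$ may depend on $\beta$, but not on $h$, on sites or on block sizes. We write $A\lessapprox B$ if $A\le C_\eta h^{-\eta}B$ for every $\eta>0$.

### 2.2 Classical results

We use the following facts. The first four concern the torus.

1. *Ginibre's inequalities* (Ginibre, 1970). For all $a,b$, we have $\langle F_a\rangle\ge0$ and $\langle F_a;F_b\rangle\ge0$. In particular, $\langle F_a\rangle$ is nondecreasing in $\beta$ and $h$.

2. *The Lee–Yang theorem* (Dunlop, 1979; Lieb and Sokal, 1981). Replace the field term in (1.1) by $\frac12\sum_x(z_x^+e^{i\theta_x}+z_x^-e^{-i\theta_x})$. The partition function does not vanish when $\operatorname{Re}z_x^\pm>0$ for all $x$.

3. *Reflection positivity and Gaussian domination* (Fröhlich, Simon and Spencer, 1976; Fröhlich et al., 1978). The measure is reflection positive in coordinate planes through sites and through midpoints of edges. For real $f$ with $\sum_xf_x=0$,
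$$
\big\langle e^{\sum_xf_xc_x}\big\rangle\le e^{(f,(-\Delta)^{-1}f)/(2\beta)},
$$
and likewise for $s_x$. Hence $\hat G(p)\le1/(\beta\omega(p))$ for $p\ne0$.

4. *Mermin's inequality* (Mermin, 1967). We have $\hat G(p)\ge M^2/(\beta\omega(p)+hM)$.

5. *Uniqueness* (Messager, Miracle-Solé and Pfister, 1978, together with the Lee–Yang theorem). For $h>0$ there is a unique translation-invariant Gibbs state. The torus measures therefore converge to it.

### 2.3 Properties of the correlation functions

The next two lemmas follow from these facts and are proved in Appendix A. The use of a zero-free region to bound cumulants goes back at least to Iagolnitzer and Souillard (1979).

**Lemma 2.1.** *For $X\in\{c_x,s_x\}$ and linear forms $\Lambda_1,\dots,\Lambda_n$,*
$$
|\langle X;\Lambda_1;\dots;\Lambda_n\rangle|\le C_nh^{-n}\prod_j|\Lambda_j|_\infty .
$$

**Lemma 2.2.** *The following hold for $0<h\le2$, with constants locally uniform in $\beta>0$.*

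(a) *$0\le H\le G$ and $\hat G(0)=M/h$, both on the torus and on $\mathbb Z^3$. The torus functions $G$ converge in $\ell^1$.*

(b) *$M^2/(\beta\omega+hM)\le\hat G\le1/(\beta\omega)$. Moreover, $\hat G(p)\lesssim(|p|^2+h)^{-1}$ on $[-\pi,\pi]^3$, and $\sum_x|x|^2G(x)\lesssim h^{-2}$.*

(c) *$G(x)\lesssim\log(4/h)/(1+|x|)$.*

(d) *If $f$ is real, supported in $B_r$ and bounded by $r^{-3}$, then $|\sum_xf_x(c_x-M)|>t$ with probability at most $2e^{-rt^2/C}$.*

Parts (a) and (c) give
$$
\sup_y\,r^{-3}\sum_{x\in B_r}G(x-y)\lessapprox r^{-1},\qquad\sum_xG(x)^3\lessapprox1. \tag{2.2}
$$
For the second bound, split the sum at $|x|=1/h$.

## 3 Main Results

The three theorems below hold for every $\beta$ with $m>0$ outside a single set of Lebesgue measure zero, specified in Lemma 5.1. We first identify the constant $\kappa$.

**Theorem 3.1.** *There is $\kappa\in[m^2/\beta,1/\beta]$ such that, locally uniformly in $q\in\mathbb R^3$,*
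$$
\lim_{h\downarrow0}h\hat G_h(\sqrt h\,q)=\frac{\kappa}{|q|^2+\kappa/m}. \tag{3.1}
$$
*The zero-field correlation $G_0=\lim_{h\downarrow0}G_h$ satisfies, for every $f\in C_c(\mathbb R^3)$,*
$$
\lim_{R\to\infty}R^{-2}\sum_xf(x/R)G_0(x)=\int_{\mathbb R^3}f(x)\frac{\kappa}{4\pi|x|}\,dx. \tag{3.2}
$$

Our principal result is the following.

**Theorem 3.2 (Square-root law).** *As $h\downarrow0$,*
$$
\chi(h)\sim\frac1{16\pi}\Big(\frac\kappa m\Big)^{3/2}h^{-1/2},\qquad M(h)-m\sim\frac1{8\pi}\Big(\frac\kappa m\Big)^{3/2}h^{1/2}.
$$

By (3.2), both $\kappa$ and $m$ are determined by the zero-field state, so these formulas contain no free parameter.

We now turn to the fluctuations. Let $\Phi$ be the centered Gaussian generalized field on $\mathbb R^3$ whose covariance has Fourier transform (3.1). Let $\Phi_\varepsilon(y)$ be its average over $y+[0,\varepsilon)^3$. Since the function in (3.1) is square integrable, the limit
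$$
{:}\Phi^2{:}(f)=\lim_{\varepsilon\downarrow0}\int f(y)\big(\Phi_\varepsilon(y)^2-\mathrm E\,\Phi_\varepsilon(y)^2\big)\,dy \tag{3.3}
$$
exists in $L^2$ for $f\in C_c^\infty(\mathbb R^3)$. It is the Wick square of $\Phi$, a double Wiener–Itô integral.

**Theorem 3.3.** *Jointly for finitely many $f\in C_c^\infty(\mathbb R^3)$, as $h\downarrow0$,*
$$
\Big(h^{5/4}\sum_xf(\sqrt h\,x)s_x,\ \ h\sum_xf(\sqrt h\,x)(c_x-M)\Big)\xrightarrow{d}\Big(\Phi(f),\ -\frac1{2m}{:}\Phi^2{:}(f)\Big).
$$

## 4 Correlation Inequalities for Two Replicas

Let $\theta,\theta'$ be independent samples of the model, with joint expectation $\mathrm E$. A prime denotes evaluation at $\theta'$. We prove the inequalities of this section on the torus. They involve only continuous local observables, so they pass to $\mathbb Z^3$.

### 4.1 Domination by the longitudinal correlation

The first lemma combines the change of variables of Monroe (1975) and Dunlop (1976) with the insertion of a nonnegative factor, as in Lebowitz (1977).

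**Lemma 4.1.** *Let $A,B$ be polynomials in $(c_x)$ with nonnegative coefficients. Let $\Psi\ge0$ be a continuous function of finitely many products $c_yc_y'$. Then $\mathrm E[(A-A')(B-B')\Psi]\ge0$.*

*Proof.* At each site put $(t_1,t_2,t_3,t_4)=(c+c',c-c',s'+s,s'-s)$. The exponent of the product density, $A-A'$ and $B-B'$ are polynomials in these variables with nonnegative coefficients. It thus suffices to show that $\Psi$ times any monomial has a nonnegative integral under the uniform measure.

At one site, consider the maps sending $(\theta,\theta')$ to $(\theta',\theta)$, to $(-\theta,-\theta')$ and to $(\pi-\theta,\pi-\theta')$. They preserve $\Psi$ and the uniform measure. They flip the signs of $(t_2,t_4)$, $(t_3,t_4)$ and $(t_1,t_2)$, respectively. Hence the integral vanishes unless the four exponents at each site have the same parity. In that case the integrand is nonnegative, because $t_1t_2t_3t_4=(c^2-c'^2)^2$. ∎

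**Lemma 4.2.** *With $C$ depending only on $|a|_1$, $|b|_1$ and a positive lower bound for $M$,*
$$
0\le\langle F_a;F_b\rangle\le C\sum_{x\in\operatorname{supp}a}\ \sum_{y\in\operatorname{supp}b}H(x-y).
$$

*Proof.* For monomials $A,B$ in $(c_x)$, expanding the product gives
$$
\tfrac12\mathrm E[(A-A')(B-B')c_yc_y']=M\langle Ac_y;B\rangle-\langle Ac_y\rangle\langle c_y;B\rangle. \tag{4.1}
$$
Lemma 4.1 with $\Psi=1-c_yc_y'$ therefore yields
$$
M\langle Ac_y;B\rangle\le\langle A;B\rangle+\langle c_y;B\rangle.
$$
Induction on both degrees gives the asserted bound for the covariance of $\prod_xc_x^{|a_x|}$ and $\prod_yc_y^{|b_y|}$. The first product is a nonnegative combination of cosines in which $F_a$ has coefficient at least $2^{-|a|_1}$, and similarly for the second. Ginibre's inequality completes the proof. ∎

For $A,B$ in the real linear span of the $F_a$, we may now define
$$
(A\mid B)=\sum_z\langle A;\tau_zB\rangle,\qquad\|A\|^2=(A\mid A).
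$$
The series converges absolutely. The form is positive semidefinite, since $\|A\|^2$ is a limiting variance per site. It vanishes on constants and is unchanged by translating either argument. In particular, it does not distinguish $\bar c_r$ from $c_0$.

Let $\mathcal E=\sum_{i=1}^3\cos(\theta_0-\theta_{e_i})$. On the torus,
$$
\partial_h\langle A\rangle=(A\mid c_0),\qquad\partial_\beta\langle A\rangle=(A\mid\mathcal E). \tag{4.2}
$$
By Lemmas 2.2(a) and 4.2, the right-hand sides are locally bounded and converge as $L\to\infty$. So (4.2) holds on $\mathbb Z^3$ in integrated form. By Vitali's theorem and (A.1) below, $\chi=\|c_0\|^2=\sum_xH(x)$ for every $h>0$.

### 4.2 A Cauchy–Schwarz inequality

The next lemma uses the half-angle variables of Ginibre (1970). Related inequalities appear in Dunlop and Newman (1975) and Messager, Miracle-Solé and Pfister (1978).

**Lemma 4.3.** *Let $U$ be a real trigonometric polynomial such that $U(\varphi+\psi,\varphi-\psi)=-V(\varphi)V(\psi)$, where $V$ is real and odd. Put $[a,b]=\mathrm E[U(\theta,\theta')F_aF_b']$. Then*
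$$
[a,0]\ge0,\qquad[a,b]^2\le[a+b,0]\,[a-b,0].
$$

*Proof.* The map $(\varphi,\psi)\mapsto(\theta,\theta')=(\varphi+\psi,\varphi-\psi)$ preserves the uniform measure. In the new variables the density is proportional to
$$
\exp\Big(2\beta\sum_{x\sim y}\cos(\varphi_x-\varphi_y)\cos(\psi_x-\psi_y)+2h\sum_x\cos\varphi_x\cos\psi_x\Big).
$$
Expanding the exponential shows that this kernel is positive semidefinite. It is also even in $\varphi$.

The map $\theta'\mapsto-\theta'$ exchanges $\varphi$ and $\psi$, so it preserves $U$. We may therefore replace $F_aF_b'$ by
$$
\cos(a\cdot\theta+b\cdot\theta')=\cos\big((a+b)\cdot\varphi+(a-b)\cdot\psi\big).
$$
Expand the last cosine. The product of cosines contributes zero because $V$ is odd. With $V_a(\varphi)=V(\varphi)\sin(a\cdot\varphi)$, we obtain
$$
[a,b]=\mathrm E[V_{a+b}(\varphi)V_{a-b}(\psi)].
$$
Both claims follow from positive semidefiniteness. ∎

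We need two choices of $U$. The first is $U=F_v-F_v'$, with $V=\sqrt2\sin(v\cdot\varphi)$. It gives
$$
\big(\langle F_v;F_a\rangle\langle F_b\rangle-\langle F_a\rangle\langle F_v;F_b\rangle\big)^2\le\langle F_v;F_{a+b}\rangle\langle F_v;F_{a-b}\rangle. \tag{4.3}
$$
The second is
$$
U=\mathbb A_r\big(c_wc_{w'}s'_ws'_{w'}-s_ws_{w'}c'_wc'_{w'}\big),\qquad V=r^{-3}\sum_{w\in B_r}\sin2\varphi_w.
$$
It is admissible because $\sin2\varphi=sc'+cs'$ and $\sin2\psi=sc'-cs'$. Its bracket is
$$
[a,b]_r=\mathbb A_r\big(\langle c_wc_{w'}F_a\rangle\langle s_ws_{w'}F_b\rangle-\langle s_ws_{w'}F_a\rangle\langle c_wc_{w'}F_b\rangle\big). \tag{4.4}
$$

Finally, define
$$
S_r=\mathbb A_r(c_wc_{w'}\mid\mathcal E),\qquad T_r=\mathbb A_r\big[G\cdot(c_wc_{w'}\mid\mathcal E)-\Gamma\cdot(s_ws_{w'}\mid\mathcal E)\big]. \tag{4.5}
$$
Each is a sum of nonnegative terms indexed by the edges $\{x,y\}$ of $\mathbb Z^3$. For $S_r$ this is Ginibre's inequality. For $T_r$ the terms are $[\mathbf 1_x-\mathbf 1_y,0]_r$.

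## 5 Proofs of Main Results

Section 5.1 reduces the longitudinal spin to a quadratic form. Sections 5.2–5.4 deduce the three theorems. The following lemma, proved in Appendix A, specifies the temperatures that we treat.

**Lemma 5.1.** *For almost every $\beta>0$, we have $S_r+rT_r\lessapprox1$, uniformly over $0<h\le1$ and powers of two $r\le1/h$.*

Fix such a $\beta$ with $m>0$, and let $h$ be small.

### 5.1 Reduction to a quadratic form

In view of (2.1), we must show that $Z_\ell$ and $Q_\ell$ are negligible at a suitable scale $\ell$. Since no sharp upper bound on $\chi$ is available yet, we measure errors against
$$
\chi_*=\chi+h^{-1/2}.
$$

**Lemma 5.2.** *For $h^{-1/5}\le r\le h^{-1/2}$, we have $\sum_z|\langle Z_r;\tau_zZ_r\rangle|\lessapprox h^{1/15}\chi_*$.*

*Proof.* Put
$$
\Psi=r^{-3}\sum_{y\in B_r}c_yc_y'-M^2=r^{-3}\sum_{y\in B_r}(c_y-M)c_y'+M(\bar c_r'-M).
$$
Apply Lemma 2.2(d) to both terms, conditioning on $\theta'$ in the first. With $t=r^{-1/3}$, the probability that $|\Psi|>t$ is at most $4e^{-r^{1/3}/C}$.

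Let $B$ be $\tau_z\bar c_r$ or $\tau_z\bar c_r^2$. Averaging (4.1) with $A=c_w$ and $y=w'$ gives
$$
\tfrac12\mathrm E[(\bar c_r-\bar c_r')(B-B')\Psi]=M\langle Z_r;B\rangle-\mathbb A_r\big[H\,\langle c_{w'};B\rangle\big].
$$
Let $\Psi_t$ be $\Psi$ truncated to $[-t,t]$, and apply Lemma 4.1 to $t\pm\Psi_t$. Together with (2.2), this yields
$$
|\langle Z_r;B\rangle|\lessapprox r^{-1/3}\langle\bar c_r;B\rangle+e^{-r^{1/3}/C}.
$$
By Lemma 4.2, the sum of the right-hand side over $|z|\le h^{-2}$ is $O(h^{1/15}\chi+1)$. Up to a constant, $\tau_zZ_r$ is a bounded linear combination of the two choices of $B$, so this range of $z$ is under control. By Lemmas 4.2 and 2.2(a,b), the remaining $z$ contribute at most $C\sum_{|x|>h^{-2}/2}G(x)\lesssim h^2$. ∎

The next lemma is the central estimate.

**Lemma 5.3.** *Let $r\le h^{-1/2}$ be a power of two, and let $F=\cos(\theta_x-\theta_y)$ with $|x-y|_1\le6r$. Then*
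$$
(Q_r\mid F)\lessapprox r\sqrt\chi,\qquad|(P_r\mid F)|\lessapprox\sqrt{r\chi}+r+\chi/r.
$$

*Proof.* Choose a nearest-neighbor path $x=x_0,\dots,x_n=y$ with $n\le6r$. Let $a_k=\mathbf 1_{x_0}-\mathbf 1_{x_k}$ and $f_k=\langle F_{a_k}\rangle$. Then $m^2\le f_k\le1$. For $w,w'\in B_r$, put
$$
p_k=\langle c_wc_{w'};F_{a_k}\rangle/f_k,\qquad q_k=\langle s_ws_{w'};F_{a_k}\rangle/f_k,
$$
so that $p_0=q_0=0$. Write $\Delta p_k=p_{k+1}-p_k$, and similarly for $q_k$. Also put
$$
A_k=\langle c_wc_{w'};F_{a_{k+1}-a_k}\rangle,\qquad D_k=\sum_{u\in\{w,w'\}}\ \sum_{v\in\{x_0,x_k,x_{k+1}\}}H(u-v).
$$

Let $\mathcal S$ denote averaging over $w,w'$ and summing over all translates of the path. The vector $a_{k+1}-a_k$ corresponds to a single edge. Hence Lemma 5.1 and (2.2) give
$$
\mathcal SA_k\le S_r\lessapprox1,\qquad\mathcal SD_k\lesssim\chi,\qquad\mathcal SD_k^3\lessapprox1. \tag{5.1}
$$

Apply (4.3) with $a=a_{k+1}$, $b=a_k$ and $F_v=c_wc_{w'}\pm s_ws_{w'}$. For either sign, $0\le\langle F_v;F_{a-b}\rangle\le2A_k$, because the two covariances are nonnegative and add up to $2A_k$. Using Lemma 4.2 as well, we get
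$$
|\Delta p_k|+|\Delta q_k|\lesssim\sqrt{A_kD_k},\qquad|p_k|+|q_k|\lesssim D_k. \tag{5.2}
$$
Since $(Q_r\mid F)=f_n\,\mathcal S(p_n+q_n)$, the first claim follows from (5.1), (5.2) and the Cauchy–Schwarz inequality.

For the second claim, (4.4) gives
$$
\begin{aligned}
\frac{[a_{k+1},a_k]_r}{f_kf_{k+1}}&=\mathbb A_r\big[(\Gamma+p_{k+1})(G+q_k)-(G+q_{k+1})(\Gamma+p_k)\big]\\
&=\mathbb A_r\big[G\,\Delta p_k-\Gamma\,\Delta q_k\big]+\mathbb A_r\big[q_k\,\Delta p_k-p_k\,\Delta q_k\big].
\end{aligned} \tag{5.3}
$$
We sum this identity over translates of the path. The sum of $[a_{k+1}-a_k,0]_r$ is at most $T_r$. The sum of $[a_{k+1}+a_k,0]_r$ is $O(\chi)$ by Lemma 4.2. By Lemma 4.3 and Cauchy–Schwarz, the left-hand side of (5.3) thus has absolute sum at most
$$
C\sqrt{T_r\chi}\lessapprox\sqrt{\chi/r}.
$$
By (5.1) and (5.2), the last term of (5.3) has absolute sum at most $C(\mathcal SA_k)^{1/2}(\mathcal SD_k^3)^{1/2}\lessapprox1$.

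The remaining term telescopes in $k$. Therefore
$$
|\mathcal S(Gp_n-\Gamma q_n)|\lessapprox\sqrt{r\chi}+r.
$$
Finally, $0\le\Gamma-M^2\le G$, so Lemma 4.2 gives
$$
f_n\,\mathcal S(Gp_n-\Gamma q_n)=-M^2(P_r\mid F)+O(\chi\,\mathbb A_rG).
$$
The claim follows from (2.2). ∎

From now on, $\ell=\ell(h)$ is the power of two in $[h^{-9/20},2h^{-9/20})$.

**Lemma 5.4.** *We have $\|Q_\ell\|^2\lessapprox h^{1/40}\chi_*$ and $\|2Mc_0+P_\ell\|\lesssim h^{1/100}\sqrt{\chi_*}$.*

*Proof.* Let $r_0$ be the power of two in $[h^{-1/5},2h^{-1/5})$. Note that $\sqrt\chi\le h^{1/4}\chi_*$. The first bound of Lemma 5.3 gives $\|Q_{r_0}\|^2\lessapprox h^{1/20}\chi_*$.

For a power of two $r\in[r_0,\ell)$, identity (2.1) gives
$$
\|Q_{2r}\|^2-\|Q_r\|^2=(P_{2r}-P_r+Z_{2r}-Z_r\mid Q_{2r}+Q_r).
$$
For the terms with $P$, use the second bound of Lemma 5.3. For the terms with $Z$, use Lemma 5.2, Cauchy–Schwarz and the bound $\|Q_r\|+\|Q_{2r}\|\lesssim\sqrt\chi$ from Lemma 4.2. The increment is then
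$$
\lessapprox\sqrt{\ell\chi}+\ell+\chi/r_0+h^{1/30}\chi_*\lesssim h^{1/40}\chi_*.
$$
There are $O(\log(1/h))$ scales, which proves the first claim. The second follows from (2.1) and Lemma 5.2. ∎

We next evaluate covariances of quadratic forms in the transverse spins. Put
$$
Y_{R,p}=R^{-3}\sum_{x\in B_R}e^{ip\cdot x}s_x,\qquad P_{R,p}=|Y_{R,p}|^2,\qquad u_R(k)=R^{-3}\sum_{x\in B_R}e^{ik\cdot x},
$$
and $K_R=|u_R|^2$. Thus $P_{R,0}=P_R$, $0\le K_R\le1$, and $R^3K_R$ is the Fejér kernel.

**Lemma 5.5.** *Uniformly in $R,R',p,p'$,*
$$
(P_{R,p}\mid P_{R',p'})=\int\hat G(k)^2K_R(k-p)\big[K_{R'}(k-p')+K_{R'}(k+p')\big]dk+O\big((hRR')^{-3}\big).
$$

*Proof.* Write $Y=Y_{R,p}$ and $\tilde Y=Y_{R',p'}$. Odd moments of the $s_x$ vanish. So $\langle|Y|^2;\tau_z|\tilde Y|^2\rangle$ is the sum of two pairings and a fourth cumulant. By Parseval's identity, the pairings sum over $z$ to the integral. It remains to prove that, for finitely supported $v$ with $|v|\le1$,
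$$
\Big|\sum_zv(z)\big\langle Y;\overline Y;\tau_z\tilde Y;\tau_z\overline{\tilde Y}\big\rangle\Big|\lesssim(hRR')^{-3}. \tag{5.4}
$$

Restrict $z$ to one of the $R'^3$ residue classes modulo $R'$. The blocks $z+B_{R'}$ are then disjoint. With independent uniform signs $\sigma_z$, the restricted sum is the mean of
$$
\Big\langle Y;\overline Y;\sum_z\sigma_zv(z)\tau_z\tilde Y;\sum_z\sigma_z\tau_z\overline{\tilde Y}\Big\rangle.
$$
Since $Y$ is an average of single spins with unimodular coefficients, Lemma 2.1 bounds this by $Ch^{-3}R^{-3}R'^{-6}$. Summing over the classes gives (5.4). ∎

In particular, by Lemma 2.2(b),
$$
\|P_\ell\|^2=2\int\hat G^2K_\ell^2+O(h^{-3/10})\lesssim h^{-1/2}. \tag{5.5}
$$
Lemma 5.4 now gives $2M\sqrt\chi\lesssim h^{-1/4}+h^{1/100}\sqrt\chi$. For small $h$ the last term can be absorbed. We conclude that
$$
\chi\lesssim h^{-1/2},\qquad M-m\lesssim h^{1/2},\qquad\|2Mc_0+P_\ell\|\lesssim h^{-1/4+1/100}. \tag{5.6}
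$$

### 5.2 Proof of Theorem 3.1

We derive an approximate differential equation for $\hat G_h$ and then solve it. Put $\gamma=1/250$.

**Lemma 5.6.** *Uniformly in $p$ and $t\in[h,4h]$,*
$$
\hat G_t(p)=\hat G_h(p)-\frac1m\int_h^t\hat G_u(p)^2\,du+O(h^{-1+\gamma}).
$$

*Proof.* Fix $R=\lceil h^{-1/2-\gamma}\rceil$ and let $J=R^3K_R$. In the field $u\in[h,4h]$ we have $(\hat G_u*J)(p)=R^3\langle P_{R,p}\rangle$. By (4.2), its $u$-derivative is $R^3(P_{R,p}\mid c_0)$.

Lemma 5.5 gives $R^3\|P_{R,p}\|\lesssim R^{3/2}h^{-1}$. By (5.6), replacing $c_0$ with $-P_\ell/(2M)$, where $\ell=\ell(u)$, therefore costs
$$
O(R^{3/2}h^{-5/4+1/100})=O(h^{-2+\gamma}).
$$
A second application of Lemma 5.5, whose error is now $O((h\ell)^{-3})$, gives
$$
\partial_u(\hat G_u*J)=-\frac1{M(u)}(\hat G_u^2K_\ell)*J+O(h^{-2+\gamma}).
$$
We may drop $K_\ell$, because $\hat G_u^2(1-K_\ell)\lesssim\ell^2/h\lesssim h^{-19/10}$. By (5.6) we may also replace $M(u)$ with $m$.

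It remains to remove $J$. Its Fourier coefficient at $x$ differs from $1$ by at most $|x|_1/R$. Lemma 2.2 and Cauchy–Schwarz give $\sum_x|x|G_u(x)\lesssim h^{-3/2}$, and hence $\sum_x|x|(G_u*G_u)(x)\lesssim h^{-5/2}$. Convolution with $J$ thus changes $\hat G_u$ by $O(h^{-1+\gamma})$ and $\hat G_u^2$ by $O(h^{-2+\gamma})$. Integrating in $u$ finishes the proof. ∎

Define $w_h(p)=1/\hat G_h(p)-h/M(h)$. By Lemma 2.2,
$$
0\le w_h(p)\le\beta|p|^2/m^2. \tag{5.7}
$$
Compare $\hat G_t(p)$ with the solution $y(t)=\big(1/\hat G_h(p)+(t-h)/m\big)^{-1}$ of $y'=-y^2/m$. Both are at most $1/h$. By Lemma 5.6 and Grönwall's inequality, they differ by $O(h^{-1+\gamma})$ on $[h,4h]$. If $|p|^2/h$ is bounded, both are also at least a constant multiple of $1/h$. Taking reciprocals and using (5.6), we obtain
$$
w_t(p)=w_h(p)+O(h^{1+\gamma})\qquad\text{for }t\in[h,4h]\text{ and bounded }|p|^2/h. \tag{5.8}
$$

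Let $b_n(q)=4^nw_{4^{-n}}(2^{-n}q)$. For $q$ in a fixed ball, (5.8) reads $b_{n+1}(q)=4b_n(q/2)+O(4^{-\gamma n})$. Iterating,
$$
b_{n+j}(q)=4^jb_n(2^{-j}q)+O(4^{j-\gamma n}). \tag{5.9}
$$
With $h=4^{-n}$, the function
$$
\phi_n(q)=\frac h{M(h)}\hat G_h(\sqrt h\,q)=\frac1{1+M(h)b_n(q)}
$$
is the characteristic function of a symmetric probability measure, by Lemma 2.2(a). Hence $1-\phi_n(2q)\le4(1-\phi_n(q))$. With (5.7), this gives $b_n(2q)\le4b_n(q)+O(|q|^4)$.

Insert this in (5.9), taking $j=\lfloor\gamma N/4\rfloor$ and $n=N-j$:
$$
b_{N+1}(q)-b_N(q)\ge-C(4^{-j}+4^{j-\gamma n})\ge-C'4^{-\gamma N/4}.
$$
The sequence $b_N(q)$ is bounded and its negative increments are summable. So it has a limit $b(q)$. This limit satisfies $0\le b(q)\le\beta|q|^2/m^2$ and $b(q)=4b(q/2)$.

By Lévy's continuity theorem, $\phi=(1+mb)^{-1}$ is a characteristic function, and the convergence is locally uniform. Since $1-\phi(q)\lesssim|q|^2$, the corresponding law has finite second moments. Cubic symmetry makes its covariance matrix scalar. Consequently $b(q)=\lim_j4^jb(2^{-j}q)$ is a multiple of $|q|^2$. The upper bound in Lemma 2.2(b) gives $b(q)\ge\beta|q|^2-1/m$. Thus $b(q)=|q|^2/\kappa$ with $m^2/\beta\le\kappa\le1/\beta$.

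Local uniformity and (5.8) extend the limit $w_h(\sqrt h\,q)/h\to|q|^2/\kappa$ from $h=4^{-n}$ to all $h\downarrow0$. This proves (3.1). Equivalently,
$$
h\sum_xG_h(x)\delta_{\sqrt h\,x}\ \longrightarrow\ \frac{\kappa e^{-\mu|y|}}{4\pi|y|}\,dy\quad\text{weakly},\qquad\mu=\sqrt{\kappa/m}. \tag{5.10}
$$

For (3.2), note that $|\partial_hG_h(x)|\lesssim\chi\lesssim h^{-1/2}$ uniformly in $x$, by Lemma 4.2 and (5.6). Hence $G_0$ exists and $|G_0-G_h|\lesssim\sqrt h$. Take $h=\varepsilon^2/R^2$. Replacing $G_0$ with $G_h$ in (3.2) costs $O(\varepsilon)$. By (5.10), the new sum tends to $\int f(x)\kappa e^{-\varepsilon\mu|x|}(4\pi|x|)^{-1}dx$. Now let $\varepsilon\downarrow0$. ∎

### 5.3 Proof of Theorem 3.2

By (5.5) and (5.6),
$$
4M^2\chi=2\int\hat G(k)^2K_\ell(k)^2\,dk+o(h^{-1/2}).
$$
Substitute $k=\sqrt h\,q$. Since $\ell\sqrt h\to0$, we have $K_\ell(\sqrt h\,q)\to1$. Theorem 3.1 and dominated convergence, justified by Lemma 2.2(b), give
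$$
\lim_{h\downarrow0}\sqrt h\,\chi(h)=\frac1{2m^2}\int_{\mathbb R^3}\frac{\kappa^2}{(|q|^2+\mu^2)^2}\,\frac{d^3q}{(2\pi)^3}=\frac{\kappa^2}{16\pi m^2\mu}=\frac1{16\pi}\Big(\frac\kappa m\Big)^{3/2}.
$$
Integrating in $h$ gives the formula for $M(h)-m$. ∎

### 5.4 Proof of Theorem 3.3

We first treat the linear statistics. We then approximate the quadratic form by one that depends on finitely many of them. This approximation scheme is familiar from quadratic forms in independent variables; see Giraitis, Koul and Surgailis (2012, Proposition 14.3.2) and Düker and Zoubouloglou (2025, Lemma A.3).

*Step 1.* Consider $h^{5/4}\sum_xf(\sqrt h\,x)s_x$, where $f$ is a test function or the indicator of a cube. The cube may vary with $h$, provided it converges. The covariances of such statistics converge to those of $\Phi$ by (5.10). By Lemma 2.1, their joint cumulants of order $n\ge3$ are
$$
O(h^{5n/4}h^{-3/2}h^{1-n})=O(h^{(n-2)/4}).
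$$
So they converge jointly to the corresponding values of $\Phi$.

*Step 2.* For any local observable $A$,
$$
\operatorname{Var}\Big(h\sum_zf(\sqrt h\,z)\tau_zA\Big)\lesssim\sqrt h\sum_z|\langle A;\tau_zA\rangle|.
$$
This tends to zero for $A=Z_\ell$, by Lemma 5.2 and (5.6). It also does for $A=Q_\ell$, by Lemma 5.4, since these covariances are nonnegative. Replacing $\bar c_\ell$ with $c_0$ changes the weights $f(\sqrt h\,z)$ by $O(\ell\sqrt h)$, which produces an error of variance $O(\ell^2h)$. By (2.1), it therefore suffices to prove that $W_\ell$ converges to ${:}\Phi^2{:}(f)$, where
$$
W_r=h\sum_zf(\sqrt h\,z)\big(\tau_zP_r-\langle P_r\rangle\big).
$$

*Step 3.* Let $R=\lceil\varepsilon/\sqrt h\rceil$ with $0<\varepsilon\le1$, and let $h$ be so small that $\ell\le R$. By (5.4), fourth cumulants contribute $O(h^{1/2}(h\ell^2)^{-3})=O(h^{1/5})$ to $\operatorname{Var}(W_\ell-W_R)$. With $\hat f_h(p)=\sum_zf(\sqrt h\,z)e^{ip\cdot z}$, the pairings contribute
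$$
2h^2\iint|\hat f_h(k+k')|^2\,\big|u_\ell(k)u_\ell(k')-u_R(k)u_R(k')\big|^2\,\hat G(k)\hat G(k')\,dk\,dk'.
$$
Use $2\hat G(k)\hat G(k')\le\hat G(k)^2+\hat G(k')^2$, and put $p=k+k'$ modulo $2\pi$. The expression is at most
$$
Ch^2\iint|\hat f_h(p)|^2\,\hat G(k)^2\big(\min\{1,R^2|k|^2\}+R^2|p|^2\big)\,dk\,dp\lesssim R\sqrt h+R^2h.
$$
Here we used Lemma 2.2(b), $\int|\hat f_h|^2\lesssim h^{-3/2}$ and $\int|p|^2|\hat f_h|^2\lesssim h^{-1/2}$. Hence $\limsup_{h\downarrow0}\operatorname{Var}(W_\ell-W_R)\lesssim\varepsilon$.

*Step 4.* Put $X_z=h^{-1/4}\tau_z\bar s_R$, so that
$$
W_R=h^{3/2}\sum_zf(\sqrt h\,z)\big(X_z^2-\langle X_z^2\rangle\big).
$$
The bound $\hat G\le1/h$ gives $\langle X_z^2\rangle\le C_\varepsilon$ and $\langle(X_z-X_{z'})^2\rangle\le C_\varepsilon\sqrt h\,|z-z'|$. Thus $W_R$ is approximated in $L^1$, uniformly for small $h$, by Riemann sums with a fixed number of terms. By Step 1, finitely many $X_z$ with $\sqrt h\,z\to y$ converge jointly to the $\Phi_\varepsilon(y)$, together with their variances. So $W_R$ converges in law to the integral in (3.3), jointly with the linear statistics and for finitely many $f$. Letting $\varepsilon\downarrow0$ and using Step 3 completes the proof. ∎

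## 6 Some Open Questions

The method has three limitations.

**Question 1.** Do the theorems hold at every $\beta$ with $m>0$? It would suffice to prove the bound of Lemma 5.1 at every such $\beta$. Our proof of that lemma does not certify any prescribed temperature.

**Question 2.** On $\mathbb Z^4$ the susceptibility is expected to be asymptotic to a multiple of $\log(1/h)$. The errors in Lemma 5.3 are too large to detect this. Can they be improved?

**Question 3.** For $N\ge3$ spin components, (1.2) is expected to hold with an extra factor $N-1$. What can replace the inequalities of Section 4?

## Appendix A. Some Technical Results

**Proof of Lemma 2.1.** Work on the torus, with the complex fields of Section 2.2. Integrating out $\theta_x$ produces a series $\sum_n(AB/4)^n/(n!)^2$, where $A-z_x^+$ and $B-z_x^-$ are bounded. So, in each single field variable, the partition function is entire of order at most $1/2$.

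Keep the other variables in the right half-plane. By Hadamard's theorem, the logarithmic derivative is $\sum_j(z-\zeta_j)^{-1}$, and $\operatorname{Re}\zeta_j\le0$ by the Lee–Yang theorem. Hence $\operatorname{Re}\langle e^{\pm i\theta_x}\rangle_z\ge0$ throughout the Lee–Yang domain. At $z\equiv h$, these expectations equal $M\le1$. Carathéodory's inequality on complex lines through this point gives
$$
|\langle c_x\rangle_z|,\ |\langle s_x\rangle_z|\le3\qquad\text{whenever }\max_{y,\pm}|z_y^\pm-h|\le h/2. \tag{A.1}
$$
Adding $\zeta\Lambda$ to the exponent changes each $z_y^\pm$ by at most $|\zeta||\Lambda|_\infty$. Cauchy's estimates now prove the lemma on the torus, and even for all complex fields with $\max|z_y^\pm-h|\le h/4$. Finally let $L\to\infty$. ∎

**Proof of Lemma 2.2.** *Parts (a) and (b).* On the torus, integration by parts with $\sum_x\partial_{\theta_x}$ gives $h\sum_xG(x)=M$. Ginibre's inequality gives $H\ge0$.

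At $z\equiv h$, the derivative of $\langle e^{i\theta_0}\rangle_z$ in $z_x^\pm$ is $(H(x)\mp G(x))/2$. Take $z_x^\pm=h(1+\sigma_x^\pm\zeta)/(1-\sigma_x^\pm\zeta)$, with $|\zeta|<1$ and arbitrary signs $\sigma_x^\pm$. Then $\langle e^{i\theta_0}\rangle_z$ has nonnegative real part, so its $\zeta$-derivative at $0$ has modulus at most $2M$. Optimizing the signs yields
$$
h\sum_x\max\{H(x),|G(x)|\}\le M=h\sum_xG(x).
$$
Hence $H\le G$.

On $\mathbb Z^3$, Fatou's lemma gives $\hat G(0)\le M/h$, so $\hat G$ is continuous. The torus spectral measures converge weakly, and their mass at $p=0$ is at most $(hL^3)^{-1}$. The two bounds on $\hat G$ from Section 2.2 therefore pass to the limit. At $p=0$ the lower one gives $\hat G(0)=M/h$. Scheffé's lemma then gives convergence in $\ell^1$.

Combining the upper bound with $\hat G\le1/h$ gives $\hat G\lesssim(|p|^2+h)^{-1}$. The lower bound gives $\hat G(0)-\hat G(p)\le\beta\omega(p)/h^2$. Letting $p\to0$ yields the second-moment bound.

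*Part (c).* For $q\in[-\pi,\pi]^2$, put $g_q(n)=\sum_{y\in\mathbb Z^2}G(n,y)e^{iq\cdot y}$. By reflection positivity, the matrices $(g_q(i+j))_{i,j\ge0}$ and $(g_q(i+j+1))_{i,j\ge0}$ are positive semidefinite. Being bounded, $(g_q(n))_{n\ge0}$ is thus the moment sequence of a measure on $[0,1]$. In particular it is nonnegative and nonincreasing, so
$$
(n+1)g_q(n)\le\hat G(0,q)\lesssim(|q|^2+h)^{-1}.
$$
Integrating over $q$ gives $G(n,y)\lesssim\log(4/h)/(n+1)$. Cubic symmetry completes the proof.

*Part (d).* On the torus, apply Gaussian domination to multiples of $f$ minus its mean. The bounded variable $L^{-3}\sum_x(c_x-M)$ has variance at most $(hL^3)^{-1}$, so subtracting the mean has no effect as $L\to\infty$. Hence $\sum_xf_x(c_x-M)$ is sub-Gaussian on $\mathbb Z^3$, with variance proxy $(f,(-\Delta)^{-1}f)/\beta\lesssim1/r$. ∎

**Proof of Lemma 5.1.** We first obtain a bound on average over $h$. Let $I\subset(0,\infty)$ be a compact interval. By (4.2), for almost every $\beta$,
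$$
S_r=\mathbb A_r\,\partial_\beta\Gamma,\qquad T_r=\mathbb A_r\big[2G\,\partial_\beta\Gamma-\partial_\beta(G\Gamma)\big].
$$
The function $\Gamma(x)$ is nondecreasing in $\beta$ and takes values in $[0,1]$. Therefore, by Lemma 2.2(c),
$$
\int_IS_r\,d\beta\le1,\qquad\int_IT_r\,d\beta\le3\,\mathbb A_r\sup_{\beta\in I}G\lesssim\frac{\log(4/h)}r.
$$
Put $N_r=S_r+rT_r\ge0$. By Tonelli's theorem, for almost every $\beta$ and every rational $\eta>0$,
$$
\sum_{r=1,2,4,\dots}r^{-\eta}\int_0^2N_r(u)\,u^{\eta-1}\,du<\infty.
$$
For such $\beta$, and for $h\le1$ and $r\le1/h$, it follows that
$$
\int_h^{2h}N_r(u)\,du\le C_\eta h^{1-2\eta}. \tag{A.2}
$$

To make this pointwise, we bound the derivatives of $N_r$. On the torus, for a single spin component $X$,
$$
\partial_\beta\langle X\rangle_z=\sum_{i=1}^3\sum_{Y\in\{c,s\}}\sum_x\Big(\langle X;Y_x;Y_{x+e_i}\rangle_z+\langle X;Y_x\rangle_z\langle Y_{x+e_i}\rangle_z+\langle Y_x\rangle_z\langle X;Y_{x+e_i}\rangle_z\Big).
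$$
The sum over $x$ of the first term is the mean of $\langle X;\sum_x\sigma_xY_x;\sum_x\sigma_xY_{x+e_i}\rangle_z$ over independent signs. So (A.1) and the complex form of Lemma 2.1 give $\partial_\beta\langle X\rangle_z=O(h^{-2})$ when $\max|z_y^\pm-h|\le h/4$.

On the polydisc of radius $h/8$, Cauchy's estimates then give $\langle X\tilde X\rangle_z=O(h^{-1})$ and $\partial_\beta\langle X\tilde X\rangle_z=O(h^{-3})$ for any two spin components $X,\tilde X$. Restrict to uniform fields and apply Vitali's theorem. For $r\le1/h$, we find that $N_r$ extends analytically to the disc of radius $h/8$ about $h$, where it is $O(h^{-5})$. Hence $|N_r^{(n)}|\le C_nh^{-5-n}$ on $[h,17h/16]$.

Let $\delta=h^{1+\eta}/16$. Taylor's formula and the equivalence of norms on polynomials of degree less than $n$ give
$$
N_r(h)\le C_n\Big(\delta^{-1}\int_h^{h+\delta}N_r(u)\,du+\delta^n\sup_{[h,h+\delta]}|N_r^{(n)}|\Big).
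$$
Choose $n\ge5/\eta$. Then (A.2) yields $N_r(h)\le C_\eta h^{-3\eta}$. Since $\eta$ can be arbitrarily small, the lemma follows. ∎

## References

Balaban, T. and O'Carroll, M. (1999). Low temperature properties for correlation functions in classical $N$-vector spin models. *Comm. Math. Phys.* 199.

Bricmont, J., Fontaine, J.-R., Lebowitz, J. L., Lieb, E. H. and Spencer, T. (1981). Lattice systems with a continuous symmetry III. *Comm. Math. Phys.* 78.

Dario, P. and Wu, W. (2020). Massless phases for the Villain model in $d\ge3$. arXiv:2002.02946.

Dobrushin, R. L. and Major, P. (1979). Non-central limit theorems for non-linear functionals of Gaussian fields. *Z. Wahrsch. Verw. Gebiete* 50.

Düker, M.-C. and Zoubouloglou, P. (2025). Scaling limits for sample autocovariance operators of Hilbert space-valued linear processes. arXiv preprint.

Dunlop, F. (1976). Correlation inequalities for multicomponent rotators. *Comm. Math. Phys.* 49.

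Dunlop, F. (1979). Analyticity of the pressure for Heisenberg and plane rotator models. *Comm. Math. Phys.* 69.

Dunlop, F. and Newman, C. M. (1975). Multicomponent field theories and classical rotators. *Comm. Math. Phys.* 44.

Engels, J., Holtmann, S., Mendes, T. and Schulze, T. (2000). Equation of state and Goldstone-mode effects of the three-dimensional O(2) model. arXiv:hep-lat/0006023.

Fisher, M. E., Barber, M. N. and Jasnow, D. (1973). Helicity modulus, superfluidity, and scaling in isotropic systems. *Phys. Rev. A* 8.

Fröhlich, J., Israel, R., Lieb, E. H. and Simon, B. (1978). Phase transitions and reflection positivity I. *Comm. Math. Phys.* 62.

Fröhlich, J. and Rodriguez, P.-F. (2012). Some applications of the Lee–Yang theorem. *J. Math. Phys.* 53.

Fröhlich, J. and Rodriguez, P.-F. (2017). On cluster properties of classical ferromagnets in an external magnetic field. *J. Stat. Phys.* 166.

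Fröhlich, J., Simon, B. and Spencer, T. (1976). Infrared bounds, phase transitions and continuous symmetry breaking. *Comm. Math. Phys.* 50.

Ginibre, J. (1970). General formulation of Griffiths' inequalities. *Comm. Math. Phys.* 16.

Giraitis, L., Koul, H. L. and Surgailis, D. (2012). *Large Sample Inference for Long Memory Processes.* Imperial College Press.

Hasenfratz, P. and Leutwyler, H. (1990). Goldstone boson related finite size effects in field theory and critical phenomena with O(N) symmetry. *Nucl. Phys. B* 343.

Holstein, T. and Primakoff, H. (1940). Field dependence of the intrinsic domain magnetization of a ferromagnet. *Phys. Rev.* 58.

Iagolnitzer, D. and Souillard, B. (1979). Lee–Yang theory and normal fluctuations. *Phys. Rev. B* 19.

Lebowitz, J. L. (1977). Coexistence of phases in Ising ferromagnets. *J. Stat. Phys.* 16.

Lebowitz, J. L. and Penrose, O. (1975). Divergent susceptibility of isotropic ferromagnets. *Phys. Rev. Lett.* 35.

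Lieb, E. H. and Sokal, A. D. (1981). A general Lee–Yang theorem for one-component and multicomponent ferromagnets. *Comm. Math. Phys.* 80.

Mermin, N. D. (1967). Absence of ordering in certain classical systems. *J. Math. Phys.* 8.

Messager, A., Miracle-Solé, S. and Pfister, C.-E. (1978). Correlation inequalities and uniqueness of the equilibrium state for the plane rotator ferromagnetic model. *Comm. Math. Phys.* 58.

Monroe, J. L. (1975). Correlation inequalities for two-dimensional vector spin systems. *J. Math. Phys.* 16.

Patashinskii, A. Z. and Pokrovskii, V. L. (1973). Longitudinal susceptibility and correlations in degenerate systems. *Sov. Phys. JETP* 37.

Qiu, Z. (2026). Universal rotational invariance of two-point functions in cubic lattice models: Ising, Potts and O(N). arXiv:2611.35889.

Taqqu, M. S. (1975). Weak convergence to fractional Brownian motion and to the Rosenblatt process. *Z. Wahrsch. Verw. Gebiete* 31.
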